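\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CP}{C_{\rm P}}

\title{Penalty-Induced Acceleration for Sampling\\ and Volume Computation}
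\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random walk in a convex body must take short steps, so its running time is
quadratic in the width of the body. We remove the square by replacing the
boundary with an exterior penalty whose curvature pays for the force it
exerts. For a convex $L$-Lipschitz potential with Poincar\'e constant
$\Lambda^2$, a bouncing process samples to high accuracy from a warm start
with $\Ot(1+L\Lambda)$ inexact first-order queries. We combine this sampler
with a decay estimate for the covariance eigenvalues of nested convex bodies.
An arbitrary convex body in $\R^n$ can then be brought to near-isotropic
position with $\Ot(n^3)$ membership queries, or with $\Ot(n^2)$ separation
queries. Its volume can be computed to relative error $\eps$ with
$\Ot(n^3/\eps^2)$ membership queries, or with $\Ot(n^2/\eps^2)$ separation
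queries. The best earlier bound known to us, in either model, is
$\Ot(n^{3.5}+n^3/\eps^2)$.
\end{abstract}

\section{Introduction}

The volume problem asks for the volume of a convex body $K\subset\R^n$, up
to a factor $1\pm\eps$, from queries to an oracle for $K$. Dyer, Frieze and
Kannan \cite{DFK} gave the first randomized polynomial algorithm. Up to
logarithmic factors, the number of membership queries was later reduced to
$n^5$ \cite{KLS97} and to $n^4$ \cite{LV}. Cousins and Vempala \cite{CV}
reached $n^3$ for well-rounded bodies, which contain the unit ball and have
second moment $O(n)$. A general body must first be rounded by an affine map.
The algorithm of Jia, Laddha, Lee and Vempala \cite{JLLV}, in its revised
form and with Klartag's bound \cite{Klartag}, does this with $n^{3.5}$
queries. Two questions remain. Is the volume of every convex body computable
with a cubic number of membership queries? Does a separation oracle, which
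also returns a violated linear inequality, allow fewer than cubically many?

Both questions meet the same obstacle, which is diffusive motion. Suppose
that $K$ contains the unit ball and has standard deviation at most $\sigma$
in every direction. The usual walks move about $1/n$ in a given direction
per step and need $(n\sigma)^2$ steps; see \cite{KLS97,KVZ}. A particle that
keeps its velocity crosses the body after about $n\sigma$ collisions. However,
it must then be turned by a force of size $n$, in a direction that is
discontinuous and only approximately known.

Our use of an exterior penalty follows Kim, Jang and Kim \cite[Section~5]{KJK} in
state-constrained optimal control. They relax the constraint to an exterior
penalty and use the penalty to control its own singular size. An exponential
barrier bounds the leakage, bounded cost limits the occupation of the
exterior, and the problem is localized with a logarithmic margin. Our sampler
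has similar features, with an exponential profile as the penalty.
A bound on the value of that penalty limits the number of collisions. It also
makes the square of the force a bounded multiple of the curvature, which is
what accelerated mixing requires. The region where the bound fails is removed
at a logarithmic margin. No theorem of \cite{KJK} is used.

Our process is a bouncy particle sampler \cite{PdW,BVD} with Hamiltonian
flights \cite{Vanetti}. It is related to reflective slice sampling
\cite{Neal} and to the billiard walk \cite{GP}. Relaxation in time
proportional to the square root of the Poincar\'e constant was proved for
kinetic Langevin dynamics by Cao, Lu and Wang \cite{CLW}, for randomized
Hamiltonian dynamics by Lu and Wang \cite{LW}, and with reflection at a smooth
convex boundary by Eberle and L\"orler \cite{EL}. These are the closest
earlier results, and they concern exact continuous dynamics. The bouncy
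particle sampler is easy to simulate, but its rate in \cite{LW} loses a factor
$\sqrt n$. For Lipschitz potentials, the high-accuracy samplers of
\cite{GLL,FYC} have query bounds quadratic in the Lipschitz constant. We
prove the following.

\begin{enumerate}[leftmargin=2em]
\item \emph{Accelerated sampling without smoothness.}
For a convex $L$-Lipschitz potential with Poincar\'e constant $\Lambda^2$,
$\Ot(1+L\Lambda)$ first-order queries suffice from a warm start
(Theorem~\ref{thm:sampler}). The queries need only be accurate in mean square.
\item \emph{Linear dependence on the width.}
For a body containing the unit ball, uniform sampling takes $\Ot(n\sigma)$
separation queries from a warm start. Without one it takes $\Ot(nR)$, where
$R^2$ bounds the second moment (Corollary~\ref{cor:body}). Membership queries
cost a further factor $n$. For comparison, the cold-start bound of \cite{KV}
is $\Ot(n^2R^{3/2}\sigma^{1/2})$ membership queries.
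\item \emph{Rounding and volume.}
Both questions above have positive answers. Every convex body can be rounded,
and its volume estimated to fixed accuracy, with $\Ot(n^3)$ membership queries
or $\Ot(n^2)$ separation queries (Theorem~\ref{thm:volume}).
\end{enumerate}

Sections~\ref{sec:setting} and~\ref{sec:scheme} introduce the penalties and
the process, and Section~\ref{sec:confinement} proves the mixing estimate.
Section~\ref{sec:cooling} treats cold starts and integration.
Section~\ref{sec:rounding} treats rounding and collects the total cost.

\section{Convex bodies and penalty approximation}\label{sec:setting}

\subsection{Oracles and standing assumptions}

Let $n\ge2$ and let $\B$ be the closed Euclidean unit ball. For a convex body
$K$ we write $|K|$ for its volume, and $c_K$ and $\Sigma_K$ for the mean and
covariance of its uniform law. The Poincar\'e constant $\CP(\nu)$ is the least
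constant in $\Var_\nu a\le\CP(\nu)\int|\nabla a|^2d\nu$. The distance between
two laws is $\sup_{|h|\le1}|\nu(h)-\nu'(h)|$. Matrices carry the operator norm
unless marked otherwise, and $t_\pm=\max\{\pm t,0\}$. The letters $C,c$ denote
positive universal constants. The notation $\Ot$ hides a fixed power of the
logarithm of $n$, of the size parameters, and of the reciprocal accuracies.

\begin{assumption}[Input and model]\label{ass:input}
The convex body satisfies $\B\subset K\subset D\B$ for a known $D\ge2$. A
membership query decides whether $y\in K$. A separation query also returns,
when $y\notin K$, a unit vector $a$ with $a\cdot w\le a\cdot y$ for all
$w\in K$; this vector is a Borel function of $y$. Algorithms use exact real
arithmetic, elementary functions and standard one-dimensional random variables.
\end{assumption}

\begin{definition}[Sampler]
A Markov kernel $P$ is an $\eta$-sampler for a law $\nu$ if
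$\|Ph-\nu(h)\|_{L^2(\nu)}\le\eta\sup|h|$ for every bounded Borel function $h$.
\end{definition}

If the input law has a density of $L^2(\nu)$ norm at most $M$ with respect to
$\nu$, the output of an $\eta$-sampler is within $M\eta$ of $\nu$. We use the
following published results.

\begin{theorem}[Facts from convex geometry]
Let $X$ have a log-concave density $\rho$ on $\R^k$, with law $\nu$, and let
$K\subset\R^n$ be a convex body.
\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=3em]
\item \cite{Klartag} $\CP(\nu)\le C\log(2k)\|\Cov X\|$. For $k=1$,
$\CP(\nu)\le12\Var X$ \cite{Bobkov}.
\item \cite{KL} $(\sup\rho)\,(\det\Cov X)^{1/2}\le C^k$.
\item \cite{BL} If $\rho(x)e^{\alpha|x|^2/2}$ is log-concave and $\alpha>0$,
then $\CP(\nu)\le1/\alpha$.
\item \cite{Borell} $\mathbb P(|X|>t(\E|X|^2)^{1/2})\le Ce^{-ct}$ for $t\ge0$.
\item \cite[Theorem~4.1]{KLS95}
$\Sigma_K^{1/2}\B\subset K-c_K\subset(n+1)\Sigma_K^{1/2}\B$.
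\item \cite{RS} If $P_E$ is the orthogonal projection onto a $k$-dimensional
subspace $E$, then $|P_EK|\,|K\cap(y+E^\perp)|\le\binom nk|K|$ for every $y$.
\end{enumerate}
\end{theorem}

\subsection{An exterior penalty for the body}

For a convex $1$-Lipschitz function $f:\R^n\to\R$ and $\alpha\ge0$, let
$\nu_\alpha$ be the law with density proportional to
$e^{-f(x)-\alpha|x|^2/2}$. When $\alpha=0$ we assume that $e^{-f}$ is
integrable.

Under Assumption~\ref{ass:input}, the gauge $g(x)=\inf\{t>0:x\in tK\}$ is
convex and $1$-Lipschitz. So is the exterior penalty of the dilate $2nK$,
\begin{equation}\label{eq:fK}
 f_K=(g-2n)_+ .
\end{equation}

\begin{lemma}[Leakage]\label{lem:leak}
Put $a_n=\int_0^\infty e^{-t}(1+\frac t{2n})^n\,dt$. Let $Y$ be uniform on
$K$, and let $\tau>0$ be independent of $Y$ with density
$a_n^{-1}e^{-t}(1+\frac t{2n})^n$. Then $X=(2n+\tau)Y$ has density
proportional to $e^{-f_K}$, and
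\[
 \int e^{-f_K}=(2n)^na_n|K|,\qquad \E|X|^2\le Cn^2\E|Y|^2,\qquad
 \|\Cov X\|\le Cn^2\|\Sigma_K\|.
\]
\end{lemma}

\begin{proof}
The law of $X$ and the integral follow from
$e^{-f_K}=\int_0^\infty e^{-t}\mathbf1_{(2n+t)K}\,dt$. Since $a_n\ge1$, the
density of $\tau$ is at most $e^{-t/2}$. Hence $\E\tau^2\le C$, which gives the
second moment. Finally,
$\Cov X=\E(2n+\tau)^2\,\Sigma_K+\Var(\tau)\,c_Kc_K^{\mathsf T}$, and
$|c_K|\le(n+1)\|\Sigma_K\|^{1/2}$ by (F5) because $0\in K$.
\end{proof}

\subsection{Inexact first-order queries}

\begin{definition}[Inexact oracle]
A $\theta$-oracle for $f$ under $\nu$ is a pair of Borel maps
$\tilde f:\R^n\to\R$ and $q:\R^n\to\B$ such that $\tilde f\le f$ and
\[
 \|f-\tilde f\|_{L^2(\nu)}+\|q-\nabla f\|_{L^2(\nu)}\le\theta.
\]
A \emph{call} is one evaluation of this pair.
\end{definition}

The next lemma adapts the finite-difference argument of Lee, Sidford and
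Vempala \cite{LSV}.

\begin{lemma}[Cost of a call]\label{lem:oracle}
For $0<\theta<1$ there is a pair that is a $\theta$-oracle for $f_K$ under
every $\nu_\alpha$, $0\le\alpha\le1$. A call uses $O(\log(nD/\theta))$
separation queries, or $O(n\log(nD/\theta))$ membership queries.
\end{lemma}

\begin{proof}
Write $f=f_K$ and fix $\varrho\in(0,1)$. For $x\ne0$, bisection in $[1,2D]$
with $O(\log(D/\varrho))$ queries finds $\ell_-<\ell_+\le\ell_-+\varrho^2$ such
that $\ell_-x/|x|\in K$ and $y:=\ell_+x/|x|\notin K$. Set
$\tilde f(x)=(|x|/\ell_+-2n)_+$ and $\tilde f(0)=0$. Then
$0\le f(x)-\tilde f(x)\le\varrho^2|x|$.

With membership queries, let
$q_i(x)=(\tilde f(x+\varrho e_i)-\tilde f(x))/\varrho$. With separation
queries, let $a$ be the vector returned at $y$. Then $a\cdot y\ge1$, and the
linear function $w\mapsto a\cdot w/(a\cdot y)$ lies below $g$ and equals
$|x|/\ell_+$ at $x$. Put $q(x)=a/(a\cdot y)$ if $\tilde f(x)>0$, and $q(x)=0$
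otherwise. This gives $f(w)\ge\tilde f(x)+q(x)\cdot(w-x)$ for all $w$.

Let $D_i^\pm f$ be the forward and backward difference quotients with step
$\varrho$. By convexity, $D_i^-f\le\partial_if\le D_i^+f$ almost everywhere.
In both constructions, therefore,
\[
 |q_i-\partial_if|\le D_i^+f-D_i^-f+\varrho(|x|+1).
\]
Let $\rho$ be the density of $\nu_\alpha$. Its second moment decreases with
$\alpha$, so it is at most $Cn^2D^2$ by Lemma~\ref{lem:leak}. Since
$D_i^-f=D_i^+f(\cdot-\varrho e_i)$ and $|D_i^+f|\le1$,
\[
 \int(D_i^+f-D_i^-f)\rho\le\varrho\int|\partial_i\rho|
 \le\varrho\int(1+|x|)\rho\le C\varrho nD.
\]
Also $0\le D_i^+f-D_i^-f\le2$. Both oracle errors are thus at most
$C\sqrt n(\sqrt{\varrho nD}+\varrho nD)$. Projecting $q$ onto $\B$ does not
increase its error. Take $\varrho=(\theta/(nD))^C$.
\end{proof}

\section{Epigraph lift and bouncing scheme}\label{sec:scheme}

Fix a convex $1$-Lipschitz $f$ and $\alpha\ge0$, and write $\nu=\nu_\alpha$.
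We add one coordinate and penalize the constraint $s\ge f(x)$. For
$z=(x,s)\in\R^{n+1}$, put
\begin{equation}\label{eq:lift}
 W(z)=\tfrac\alpha2|x|^2+s,\qquad U(z)=e^{f(x)-s},\qquad
 \hat\nu(dz)\propto e^{-W-U}dz,\qquad \mu=\hat\nu\otimes N(0,I_{n+1}).
\end{equation}
The variable of the Gaussian factor is the velocity $v$. The flow $\Phi_t$ of
$\dot z=v$, $\dot v=-\nabla W(z)$ is explicit, needs no query, and preserves
Lebesgue measure.

The penalty acts through reflections. Given an oracle $(\tilde f,q)$,
approximate $\nabla U$ by
\[
 G(z)=e^{\tilde f(x)-s}(q(x),-1),\qquad \hat G=G/|G|,
\]
and set $\mathsf R(z,v)=(z,v-2(v\cdot\hat G)\hat G)$. For a length
$\Lambda\ge1$ and a margin $A\ge1$, define
\begin{equation}\label{eq:parameters}
 \Lambda_*=9\Lambda,\quad \gamma=\frac{\sqrt A}{\Lambda_*},\quad b=4A^{3/2},\quad
 T=24A^{3/2}\Lambda_*,\quad \lambda(z,v)=\min\{b,(v\cdot G)_+\}.
\end{equation}

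\begin{algorithm}[Penalized bouncing]\label{alg:main}
The input is $x\in\R^n$.
\begin{enumerate}[leftmargin=2em]
\item Draw a standard exponential variable $\xi$ and $v\sim N(0,I_{n+1})$. Set
$s=\tilde f(x)-\log\xi$.
\item Follow $\Phi_t$, and run independent Poisson clocks of rates $\gamma$ and $b$.
\item When the first clock rings, redraw $v$ from $N(0,I_{n+1})$.
\item When the second clock rings, make one call, and apply $\mathsf R$ with
probability $\lambda(z,v)/b$.
\item Return $x$ at time $T$, or as soon as the second clock has rung at least
$3bT$ times.
\end{enumerate}
\end{algorithm}

The process in steps 2--4 has generator $\mathcal T+\mathcal J$, where
\[
 \mathcal T=v\cdot\nabla_z-\nabla W\cdot\nabla_v,\qquad
 \mathcal Jh=\lambda\,(h\circ\mathsf R-h)+\gamma(\bar h-h),
\]
and $\bar h(z)$ is the Gaussian average of $h(z,\cdot)$. Because $G$ is inexact
and $\lambda$ is capped, $\mu$ need not be invariant. We estimate this process
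directly, so no stability of billiard trajectories is needed.

\section{Confinement and accelerated relaxation}\label{sec:confinement}

Until Theorem~\ref{thm:sampler}, assume that $f$ is smooth, that
$\CP(\nu)\le2\Lambda^2$, and that $(\tilde f,q)$ is a $2e^{-A/4}$-oracle. The
factors $2$ leave room for mollification. Norms and inner products of functions
are those of $L^2(\mu)$. Let
\[
 \mathcal L=\Delta_z-\nabla(W+U)\cdot\nabla_z .
\]
This operator is essentially self-adjoint on $C_c^\infty$ in $L^2(\hat\nu)$
\cite[Section~3.2]{BGL}.

\subsection{Occupation and curvature of the penalty}

\begin{lemma}[Occupation]\label{lem:occupation}
Under $\hat\nu$, the variables $x$ and $U$ are independent, $x$ has law $\nu$,
and $U$ is standard exponential. Moreover $\CP(\hat\nu)\le\Lambda_*^2$, and
\begin{equation}\label{eq:selfbound}
 |\nabla U|\le\sqrt2\,U,\qquad \nabla U\,\nabla U^{\mathsf T}\preceq U\,D^2U.
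\end{equation}
\end{lemma}

\begin{proof}
For fixed $x$ we have $e^{-s}|ds|=e^{-f(x)}|dU|$, which proves the first
assertion. The variable $-\log U$ is log-concave with variance $\pi^2/6$, so
its Poincar\'e constant is at most $20$ by (F1). The map
$(x,t)\mapsto(x,f(x)+t)$ is $2$-Lipschitz. Tensorization gives
$\CP(\hat\nu)\le4\max\{2\Lambda^2,20\}\le\Lambda_*^2$. Finally,
$\nabla U=U(\nabla f,-1)$, and
$D^2U-U^{-1}\nabla U\nabla U^{\mathsf T}=U\,D_z^2f\succeq0$.
\end{proof}

\begin{remark}[Uniformity in the penalty scale]
For $U=e^{(f-s)/\kappa}$ with any $\kappa>0$, the same substitution gives
$\hat\nu(U)=\kappa$. This cancels the factor $1/\kappa$ in the force, so that
$\hat\nu(|\nabla U|)\le\sqrt2$. It is the counterpart of the cancellation in
\cite{KJK}. The second inequality in \eqref{eq:selfbound} does not depend on
$\kappa$ either. We take $\kappa=1$ so that a clock of constant rate can find
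the collisions.
\end{remark}

Reflections exert the force $\nabla U$ only on average over the velocity. The
fluctuation is described by
\[
 \chi=2\Bigl(v\cdot\frac{\nabla U}{|\nabla U|}\Bigr)_-^2-1,\qquad
 \Theta\phi=v^{\mathsf T}D^2\phi\,v-\Delta\phi
 -\chi\mathbf1_{\{U\le A\}}\nabla U\cdot\nabla\phi .
\]
For a general potential, the term $\nabla U\cdot\nabla\phi$ is controlled
through $\Delta\phi$, at the price of a factor $\sqrt n$. Here the curvature of
the penalty absorbs it.

\begin{lemma}[Absorption of the force]\label{lem:absorb}
For $\phi\in C_c^\infty(\R^{n+1})$, the function $\Theta\phi$ has zero velocity
average, and $\|\Theta\phi\|\le\sqrt{7A}\,\|\mathcal L\phi\|$.
\end{lemma}

\begin{proof}
For fixed $z$, the variable $\chi$ has mean zero and variance $5$. The variable
$v^{\mathsf T}D^2\phi\,v$ has mean $\Delta\phi$ and variance
$2|D^2\phi|_{\rm HS}^2$. Put
\[
 I_1=\int|D^2\phi|_{\rm HS}^2\,d\hat\nu,\qquad
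 I_2=\int\nabla\phi^{\mathsf T}D^2U\,\nabla\phi\,d\hat\nu .
\]
By \eqref{eq:selfbound},
$\|\Theta\phi\|\le\sqrt{2I_1}+\sqrt{5AI_2}\le\sqrt{7A}\sqrt{I_1+I_2}$.
The integrated Bochner identity and the convexity of $W$ give
$I_1+I_2\le\|\mathcal L\phi\|^2$.
\end{proof}

\subsection{Localization and oracle residuals}

Put $\lambda^-=\lambda\circ\mathsf R=\min\{b,(v\cdot G)_-\}$. All errors are
contained in a scalar residual and a vector residual:
\[
 r_0=v\cdot\nabla U+\lambda^--\lambda,\qquad
 r_1=2\lambda^-(v\cdot\hat G)_-\hat G
 -(1+\chi\mathbf1_{\{U\le A\}})\nabla U+r_0v .
\]

\begin{lemma}[Logarithmic margin]\label{lem:residual}
The quantity $\omega=\|r_0\|+\|r_1\|$ satisfies $\omega\le Cne^{-A/4}$.
\end{lemma}

\begin{proof}
Since $\tilde f\le f$ and $|q|\le1$,
\[
 |G|\le\sqrt2\,U,\qquad
 |G-\nabla U|\le U\bigl(\sqrt2(f-\tilde f)+|q-\nabla f|\bigr).
\]
By Lemma~\ref{lem:occupation}, $\|G-\nabla U\|\le Ce^{-A/4}$, and the set
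\[
 \mathcal B=\{U>A\}\cup\{|v\cdot\hat G|>2\sqrt A\}
\]
has $\mu(\mathcal B)\le3e^{-A}$.

Let $\beta_v(\zeta)=2(v\cdot\zeta)_-^2\zeta/|\zeta|^2$. This map is
$6|v|^2$-Lipschitz in $\zeta$, and $\beta_v(\nabla U)=(1+\chi)\nabla U$.
Outside $\mathcal B$ we have $|v\cdot G|\le b$, so the cap is inactive and
\[
 r_0=v\cdot(\nabla U-G),\qquad r_1=\beta_v(G)-\beta_v(\nabla U)+r_0v .
\]
On $\mathcal B$, each term of $r_0$ and $r_1$ is at most $C(1+|v|^2)U$. Hence
\[
 |r_0|+|r_1|\le C(1+|v|^2)\bigl(|G-\nabla U|+U\mathbf1_{\mathcal B}\bigr).
\]
Use the independence of $z$ and $v$ for the first part, and H\"older's
inequality for the second.
\end{proof}

\subsection{Relaxation of the implemented process}

We use a corrected energy of the type introduced by Dolbeault, Mouhot and
Schmeiser \cite{DMS} and applied to jump samplers in \cite{ADNR}. Fan, Li and
Lu \cite{FLL} observed that such an energy gives the accelerated rate for
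kinetic Langevin dynamics. Remainders in the supremum norm appear in
\cite{GW}.

\begin{proposition}[Ballistic relaxation]\label{prop:relax}
Let $|h|\le1$, and let $h_t(z,v)$ be the expectation of $h$ at time $t$ for the
process with generator $\mathcal T+\mathcal J$ started at $(z,v)$. Then
\[
 |\mu(h_t)-\mu(h)|\le\omega t,\qquad
 \Var_\mu h_t\le2e^{-t/(24\sqrt A\Lambda_*)}+5\omega t .
\]
\end{proposition}

\begin{proof}
\emph{Weak equation.}
We have $|h_t|\le1$. Conditioning on the first ring of either clock shows that
$k_t=h_t\circ\Phi_{-t}$ satisfies, pointwise,
\[
 k_t=h+\int_0^t(\mathcal Jh_\tau)\circ\Phi_{-\tau}\,d\tau .
\]
The integrand is bounded. In particular $t\mapsto h_t$ is continuous in
$L^2(\mu)$. Let $\rho$ be the density of $\mu$, so that
$\mathcal T\rho=-(v\cdot\nabla U)\rho$. Let $\psi$ be smooth, with $\psi\rho$
and $\mathcal T(\psi\rho)$ integrable. Differentiate
$\langle h_t,\psi\rangle=\int k_t\,(\psi\rho)\circ\Phi_{-t}$, and use that
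$\mathsf R$ is a $\mu$-preserving involution. For almost every $t$,
\begin{equation}\label{eq:weak}
 \frac d{dt}\langle h_t,\psi\rangle=\langle h_t,\mathcal G^*\psi\rangle,\qquad
 \mathcal G^*\psi=-\mathcal T\psi+\lambda^-(\psi\circ\mathsf R-\psi)
 +\gamma(\bar\psi-\psi)+r_0\psi .
\end{equation}
We have $\mathcal G^*1=r_0$, which proves the first assertion. For
$\phi\in C_c^\infty(\R^{n+1})$, substitution gives
\begin{align}
 \mathcal G^*\phi&=-v\cdot\nabla\phi+r_0\phi,\label{eq:test0}\\
 \mathcal G^*(v\cdot\nabla\phi)&=-\mathcal L\phi-\Theta\phi
 -\gamma\,v\cdot\nabla\phi+r_1\cdot\nabla\phi .\label{eq:test1}
\end{align}

\emph{Dissipation in the velocity.}
Write $u_t=\bar h_t-\mu(h_t)$ and $h_t^\perp=h_t-\bar h_t$. Then
$V:=\Var_\mu h_t=\|u_t\|^2+\|h_t^\perp\|^2\le1$. The same differentiation,
applied to $k_t^2$, yields
\[
 \frac d{dt}\mu(h_t^2)=\mu(h_t^2\,v\cdot\nabla U)+2\mu(h_t\mathcal Jh_t)
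 \le\mu(h_t^2r_0)-2\gamma\|h_t^\perp\|^2 .
\]
The inequality uses $2h(h\circ\mathsf R-h)\le h^2\circ\mathsf R-h^2$.
Consequently
\begin{equation}\label{eq:dissipation}
 V'\le-2\gamma\|h_t^\perp\|^2+3\omega .
\end{equation}

\emph{Transfer to the position.}
The current $j_t=\overline{v h_t}$ satisfies $\|j_t\|\le\|h_t^\perp\|$ by
Bessel's inequality. Let $p_t\in H^1(\hat\nu)$ be the mean-zero function with
$\langle\nabla p_t,\nabla\phi\rangle=\langle j_t,\nabla\phi\rangle$ for all
$\phi\in H^1(\hat\nu)$. It exists by the Poincar\'e inequality, and
\begin{equation}\label{eq:p}
 \|\nabla p_t\|\le\|h_t^\perp\|,\qquad\|p_t\|\le\Lambda_*\|h_t^\perp\|.
\end{equation}
By \eqref{eq:test0} and density, every mean-zero $\phi\in H^1(\hat\nu)$
satisfies, for $t<t'$,
\begin{equation}\label{eq:du}
 |\langle u_{t'}-u_t,\phi\rangle|\le\|\nabla\phi\|
 \int_t^{t'}\bigl(\|h_\tau^\perp\|+\Lambda_*\|r_0\|\bigr)d\tau .
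\end{equation}
For $\phi\in C_c^\infty$ we have
$\langle h_t,v\cdot\nabla\phi\rangle=\langle p_t,-\mathcal L\phi\rangle$ and
$\|\nabla\phi\|\le\Lambda_*\|\mathcal L\phi\|$. The functions $\mathcal L\phi$
are dense in the mean-zero subspace of $L^2(\hat\nu)$. The two middle terms of
\eqref{eq:test1} have zero velocity average, so they pair only with
$h_t^\perp$. Lemma~\ref{lem:absorb} and $\gamma\Lambda_*=\sqrt A$ therefore give
\begin{equation}\label{eq:dp}
 \Bigl\|p_{t'}-p_t-\int_t^{t'}u_\tau\,d\tau\Bigr\|
 \le\int_t^{t'}\bigl((\sqrt7+1)\sqrt A\,\|h_\tau^\perp\|
 +\Lambda_*\|r_1\|\bigr)d\tau .
\end{equation}
Set $Q(t)=\langle p_t,u_t\rangle$, and write its increment as
$\langle p_{t'}-p_t,u_{t'}\rangle+\langle p_t,u_{t'}-u_t\rangle$. By
\eqref{eq:p}--\eqref{eq:dp}, $Q$ is Lipschitz, and almost everywhere
\begin{align}
 Q'&\ge\|u_t\|^2-(\sqrt7+1)\sqrt A\,\|u_t\|\|h_t^\perp\|
 -\|h_t^\perp\|^2-\Lambda_*\omega\notag\\
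 &\ge\tfrac12\|u_t\|^2-8A\|h_t^\perp\|^2-\Lambda_*\omega .\label{eq:Q}
\end{align}

\emph{Combined decay.}
Let $a=\gamma/(8A)=1/(8\sqrt A\Lambda_*)$ and $\mathcal H=V-aQ$. By
\eqref{eq:p}, $|\mathcal H-V|\le V/16$. Inequalities \eqref{eq:dissipation} and
\eqref{eq:Q} give
\[
 \mathcal H'\le-\gamma\|h_t^\perp\|^2-\tfrac a2\|u_t\|^2+4\omega
 \le-\tfrac a3\mathcal H+4\omega .
\]
Thus $\mathcal H(t)\le\frac{17}{16}e^{-at/3}+4\omega t$, and the variance bound
follows.
\end{proof}

We now drop the smoothness assumption.

\begin{theorem}[Accelerated sampler]\label{thm:sampler}
Let $f$ be convex and $1$-Lipschitz, let $\alpha\ge0$, and suppose that
$\CP(\nu_\alpha)\le\Lambda^2$ with $\Lambda\ge1$. For $0<\eta\le1/2$, take
$A=C_1\log(n\Lambda/\eta)$, where $C_1$ is a large universal constant. With an
$e^{-A/4}$-oracle, Algorithm~\ref{alg:main} is an $\eta$-sampler for
$\nu_\alpha$. It makes at most $C\Lambda\log^3(n\Lambda/\eta)$ calls.
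\end{theorem}

\begin{proof}
The number of calls is at most $3bT+2\le C\Lambda A^3$. First work under the
assumptions at the start of this section. Let $P$ be the kernel of the
algorithm, and let $h$ be a function of $x$ with $|h|\le1$.

If step 1 used $f$ instead of $\tilde f$, it would draw $(s,v)$ from the
conditional law under $\mu$ given $x$. The density of $-\log\xi$ has total
variation $2/e<1$. This replacement therefore changes $Ph(x)$ by at most
$f(x)-\tilde f(x)$. The early stop in step 5 has probability at most $e^{-bT}$.
Jensen's inequality and Proposition~\ref{prop:relax} give
\[
 \|Ph-\nu(h)\|_{L^2(\nu)}
 \le(2e^{-A}+5\omega T)^{1/2}+\omega T+2e^{-A/4}+2e^{-bT}.
\]
By Lemma~\ref{lem:residual}, $\omega T\le Cn\Lambda A^{3/2}e^{-A/4}$. The right
side is at most $\eta$ when $C_1$ is large.

For general $f$, convolve with a smooth even probability density supported in
$\varrho\B$. The result $f_\varrho$ is convex and $1$-Lipschitz, satisfies
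$f\le f_\varrho\le f+\varrho$, and has $\nabla f_\varrho\to\nabla f$ almost
everywhere. The density of its target with respect to $\nu$ tends uniformly to
one. For small $\varrho$, that target has Poincar\'e constant at most
$2\Lambda^2$, and the given pair is a $2e^{-A/4}$-oracle for $f_\varrho$. The
kernel $P$ does not depend on $\varrho$, so we may let $\varrho\downarrow0$.
\end{proof}

\begin{remark}[General Lipschitz constant]
For an $L$-Lipschitz potential, the change of variables $x\mapsto Lx$ gives
$\Ot(1+L\Lambda)$ calls. Exact values and Borel subgradients form a
$0$-oracle. Only $\log M$ enters the cost of starting from a density of
$L^2$ norm $M$.
\end{remark}

\section{Sampling and integration from a cold start}\label{sec:cooling}

\subsection{Error propagation along a chain of samplers}

\begin{lemma}[Conditional accuracy]\label{lem:chain}
For $j\ge1$, let $P_j$ be an $\eta$-sampler for $\mu_j$, and suppose that
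$\|d\mu_{j-1}/d\mu_j\|_{L^2(\mu_j)}\le2$. Let the law of $X_0$ be within $\eta$
of $\mu_0$, and let $X_j\sim P_j(X_{j-1},\cdot)$. Then the law of $X_j$ is within
$(2j+1)\eta$ of $\mu_j$, and
\[
 \E\bigl|\E[h(X_j)\mid X_0,\dots,X_{j-1}]-\mu_j(h)\bigr|\le4j\eta\sup|h| .
\]
\end{lemma}

\begin{proof}
For $|h|\le1$, the function $\varphi=|P_jh-\mu_j(h)|$ is at most $2$, and
$\mu_{j-1}(\varphi)\le2\eta$ by Cauchy--Schwarz. Hence $\mu_{j-1}P_j$ is within
$2\eta$ of $\mu_j$, and the first claim follows by induction. Consequently
$\E\varphi(X_{j-1})\le2\eta+2(2j-1)\eta$.
\end{proof}

\subsection{Gaussian cooling}

We use the cooling schedule of Cousins and Vempala \cite{CV}. Only the cost of
each phase changes.

\begin{proposition}[Cold start and integration]\label{prop:cooling}
Let $f$ be convex, $1$-Lipschitz and minimal at $0$. Suppose that
$\int|x|^2d\nu_0\le R^2$ for a known $R\ge2$. Assume that, for each $\theta>0$,
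a $\theta$-oracle under all $\nu_\alpha$, $0\le\alpha\le1$, is available. For
$\delta,\eps\in(0,1/2]$:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item $\Ot(R)$ calls produce a point whose law is within $\delta$ of $\nu_0$;
\item $\Ot(\sqrt nR/\eps^2)$ calls estimate $\int e^{-f}$ to relative error
$\eps$ with probability at least $9/10$.
\end{enumerate}
The required $\theta$ is inverse polynomial in $n,R,1/\delta,1/\eps$.
\end{proposition}

\begin{proof}
\emph{Schedule and overlaps.}
Put $m(\alpha)=\max\{1,\min\{n,\alpha R^2\}\}$ and $m_i=m(\alpha_i)$. Start from
$\alpha_1=1$. If $\alpha_i>R^{-2}$, set
$\alpha_{i+1}=\alpha_i/(1+m_i^{-1/2})$. Otherwise set $\alpha_{i+1}=0$ and stop
with $N=i+1$. Define $\rho_0=e^{-|x|^2/2}$ and
$\rho_i=e^{-f-\alpha_i|x|^2/2}$ for $i\ge1$. Let $Z_i=\int\rho_i$, let $\mu_i$
have density $\rho_i/Z_i$, and put $w_i=d\mu_{i-1}/d\mu_i$. We claim that
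\begin{equation}\label{eq:overlap}
 \mu_i(w_i^2)\le e,\qquad1\le i\le N .
\end{equation}
For $i=1$, the left side is $\mu_0(e^f)\mu_0(e^{-f})$, which is at most $e$ by
Gaussian concentration. For $i=N$, Jensen's inequality gives
$w_N\le Z_N/Z_{N-1}\le e^{1/2}$.

For the other indices, let $F(\alpha)=\log\int e^{-f-\alpha|x|^2/2}$.
Integration by parts gives $\int x\cdot(\nabla f+\alpha x)\,d\nu_\alpha=n$, and
$x\cdot\nabla f\ge0$. The second moment decreases with $\alpha$, so it is at
most $\min\{n/\alpha,R^2\}$. By (F3),
\[
 F''(\alpha)=\Var_{\nu_\alpha}(|x|^2/2)\le m(\alpha)/\alpha^2,
\]
and the right side is decreasing. With $\beta=\alpha_{i+1}>0$ and
$t=\alpha_i-\beta=\beta m_i^{-1/2}$,
\[
 \log\mu_{i+1}(w_{i+1}^2)=F(\beta+2t)-2F(\beta+t)+F(\beta)
 \le t^2m(\beta)/\beta^2\le1 .
\]

\emph{Sampling.}
By (F3) and (F1), Theorem~\ref{thm:sampler} applies to $\mu_i$ with
$\Lambda_i=\alpha_i^{-1/2}$ for $i<N$, and with $\Lambda_N=CR\sqrt{\log n}$.
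Every positive $\alpha_i$ is at least $R^{-2}/2$, so
$\sqrt{m_i}\Lambda_i\le CR\sqrt{\log n}$. Each interval $(\alpha/2,\alpha]$
contains $O(\sqrt{m(\alpha)})$ of the $\alpha_i$. Therefore
\begin{equation}\label{eq:sums}
 \sum_im_i^{-1/2}\le C\log R,\qquad\sum_i\Lambda_i=\Ot(R).
\end{equation}
Start from the Gaussian $\mu_0$ and apply one sampler for each $\mu_i$.
Lemma~\ref{lem:chain} with $\eta=\delta/(2N+1)$ proves (i).

\emph{Integration.}
Now apply the sampler for $\mu_i$ successively
$k_i=\lceil C\sqrt{m_i}\,\eps^{-2}\log R\rceil$ times. By \eqref{eq:sums}, the
cost is $\Ot(\sqrt nR/\eps^2)$, and the constant can be chosen so that
$S:=\sum_i1/k_i\le10^{-5}\eps^2$. Let $\hat Z$ be $Z_0=(2\pi)^{n/2}$ divided by
the product of the phase averages of $\rho_{i-1}/\rho_i$. Then
$Z_N/\hat Z=\prod_i\hat w_i$, where $\hat w_i$ is the phase average of $w_i$.

Put $k=\sum_ik_i$ and $M=10^3k/\eps$. Below, $\eta$ and $\theta$ are
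sufficiently high fixed powers of $1/M$, or smaller. By \eqref{eq:overlap} and
Lemma~\ref{lem:chain}, no sampled value of any $w_i$ exceeds $M$, except with
probability $1/100$. The truncated weight $w_i'=\min\{w_i,M\}$ satisfies
$|\mu_i(w_i')-1|\le e/M$.

Let $\zeta_i$ be the phase average of $w_i'-\mu_i(w_i')$. By
Lemma~\ref{lem:chain}, each of the $k$ centered summands has second moment at
most $e+4k\eta M^2$. The product of two distinct summands has expectation at
most $4k\eta M^2$ in absolute value. Hence
\[
 \E\Bigl(\sum_i\zeta_i\Bigr)^2\le3S,\qquad\E\sum_i\zeta_i^2\le3S .
\]
Both random quantities are at most $\eps^2/100$, except with probability
$1/100$. Since $Ne/M\le\eps/100$ and $|\log(1+t)-t|\le t^2$ for $|t|\le1/2$, we
obtain $|\log\prod_i\hat w_i|\le\eps/5$.

Only the first ratio, $\rho_0/\rho_1=e^f$, involves $f$. The algorithm uses
$e^{\tilde f}$ there. By Markov's inequality and Lemma~\ref{lem:chain},
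$f-\tilde f\le\eps/10$ at all $k_1$ points, except with probability $1/100$.
This proves (ii).
\end{proof}

\subsection{Uniform distributions}

From here on, a call is a call to the oracle of Lemma~\ref{lem:oracle}. It costs
$\Ot(1)$ separation queries or $\Ot(n)$ membership queries.

\begin{corollary}[Convex bodies]\label{cor:body}
Let $K$ satisfy Assumption~\ref{ass:input}, and let $\sigma,R\ge1$ be known.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item If $\Sigma_K\preceq\sigma^2I$, there is an $\eta$-sampler for the uniform
law on $K$ that makes $\Ot(n\sigma)$ calls.
\item If $|K|^{-1}\int_K|y|^2dy\le R^2$, then $\Ot(nR)$ calls produce a point
whose law is within $\delta$ of uniform. Moreover, $\Ot(n^{3/2}R/\eps^2)$ calls
estimate $|K|$ to relative error $\eps$ with probability at least $9/10$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $f=f_K$. The random map $y\mapsto(2n+\tau)y$ of Lemma~\ref{lem:leak} sends
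the uniform law to $\nu_0$ and preserves directions. Conversely, if $\xi$ is
uniform on $[0,1]$, the map $x\mapsto\xi^{1/n}x/g(x)$ sends $\nu_0$ to the
uniform law. We implement it as $x\mapsto\xi^{1/n}\ell_-x/|x|$, with $\ell_-$
from the proof of Lemma~\ref{lem:oracle}. For each $x\ne0$, this changes the
output law by at most $2n\varrho^2$.

For (i), place the sampler of Theorem~\ref{thm:sampler} between these two maps.
Lemma~\ref{lem:leak} and (F1) allow $\Lambda=Cn\sigma\sqrt{\log n}$, and Jensen's
inequality transfers the $L^2$ bound through the first map. For (ii), apply
Proposition~\ref{prop:cooling} with $CnR$ in place of $R$, and use
Lemma~\ref{lem:leak}.
\end{proof}

\section{Rounding and total query complexity}\label{sec:rounding}

As in \cite{KLS97,JLLV}, we round the intersections of $K$ with growing balls.
As in \cite{JLLV}, the widest directions are corrected first, from few samples.
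Here the radius of the ball can be doubled at each stage. The next lemma shows
that a doubling creates only $O(n/\sigma)$ directions of width $\sigma$. This
offsets the cost $\Ot(n\sigma)$ of a sample.

\subsection{Covariance eigenvalues of a subset}

\begin{lemma}[Eigenvalue decay]\label{lem:decay}
Let $K\subset K^+$ be convex bodies in $\R^n$ with $\Sigma_{K^+}\preceq I$. Let
$\sigma_1^2\ge\dots\ge\sigma_n^2$ be the eigenvalues of $\Sigma_K$. Then
$\sigma_k\le Cn/k$ for every $k$, and
\begin{equation}\label{eq:effective}
 \tr\bigl(t^2\Sigma_K(I+t^2\Sigma_K)^{-1}\bigr)\le Cnt\qquad(t>0).
\end{equation}
\end{lemma}

\begin{proof}
Let $E$ be spanned by the first $k$ eigenvectors. Let $\rho$ and $\rho^+$ be the
densities of the projections onto $E$ of the uniform laws on $K$ and $K^+$.
They are log-concave. By (F2), $\sup\rho\le(C/\sigma_k)^k$, and hence
$|P_EK|\ge(\sigma_k/C)^k$.

The covariance of $\rho^+$ is at most $I$, so its entropy is at most that of
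the standard Gaussian. Thus $\sup\rho^+\ge(2\pi e)^{-k/2}$. By (F6),
\[
 |P_EK|\le|P_EK^+|\le\binom nk\big/\sup\rho^+\le(Cn/k)^k .
\]
This proves $\sigma_k\le Cn/k$. The trace in \eqref{eq:effective} is then at most
$\int_0^\infty\min\{1,(Cnt/x)^2\}\,dx=2Cnt$.
\end{proof}

\begin{remark}[An explicit extremal case]
The order $n/k$ is attained. The cross-polytope $\{\sum_i|x_i|\le n\}$ has
covariance at most $2I$. Its section by a $k$-dimensional coordinate subspace
has variance $2n^2/((k+1)(k+2))$ in each direction of that subspace, and it is
a limit of convex bodies inside the cross-polytope.
\end{remark}

\subsection{Empirical moments along the chain}

Covariance estimation from a Markov chain is studied in \cite{KZ}. We need a
version for $\eta$-samplers. It rests on the matrix Freedman inequality
\cite{Tropp}: if $S_k$ is a sum of symmetric $m\times m$ martingale differences
of norm at most $M$, with predictable quadratic variation $V_k$, then
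\begin{equation}\label{eq:freedman}
 \mathbb P(\|S_k\|\ge t,\ \|V_k\|\le w)
 \le2m\exp\Bigl(-\frac{t^2/2}{w+Mt/3}\Bigr).
\end{equation}

\begin{lemma}[Empirical moments]\label{lem:moments}
Let $H\succeq\Sigma_K$ satisfy $\tr(H^{-1}\Sigma_K)\le d$, where $1\le d\le n$.
For $0<\delta\le1/2$, take $k=\lceil Cd\log^3(n/\delta)\rceil$ and
$\eta\le(\delta/(nk))^C$. Let the law of $Y_0$ be within $\eta$ of uniform on
$K$, and generate $Y_1,\dots,Y_k$ by iterating an $\eta$-sampler for the uniform
law. With probability at least $1-\delta$, their empirical mean $\hat c$ and
covariance $\hat\Sigma$ satisfy
\[
 |H^{-1/2}(\hat c-c_K)|\le\tfrac14,\qquad
 -\tfrac12H\preceq\hat\Sigma-\Sigma_K\preceq\tfrac12H .
\]
\end{lemma}

\begin{proof}
For $y\in K$, put $\zeta(y)=(H^{-1/2}(y-c_K),1)\in\R^{n+1}$. Under the uniform
law, $\zeta\zeta^{\mathsf T}$ has mean
$S=\operatorname{diag}(H^{-1/2}\Sigma_KH^{-1/2},1)\preceq I$, of trace at most
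$2d$. Set
\[
 M=C'd\log^2(nk/\delta),\qquad F=\zeta\zeta^{\mathsf T}\mathbf1_{\{|\zeta|^2\le M\}} .
\]
By (F4), for a large universal $C'$, the uniform mean of $F$ is within $1/100$
of $S$. By (F4) and Lemma~\ref{lem:chain}, none of the $Y_j$ is truncated, except
with probability $\delta/3$.

Apply Lemma~\ref{lem:chain} to each entry of $F$, and then Markov's inequality.
Except with probability $\delta/3$, all the conditional means
$\bar F_j=\E[F(Y_j)\mid Y_0,\dots,Y_{j-1}]$ are within $1/50$ of $S$. The
martingale differences $F(Y_j)-\bar F_j$ have norm at most $M$. Since
$F^2\preceq MF$, their quadratic variation on this event is at most $2kM$.

Use \eqref{eq:freedman} with $t=k/50$. The resulting probability is at most
$2(n+1)e^{-ck/M}$, which is below $\delta/3$ when the constant in $k$ is large.
Outside the three exceptional events,
\[
 \Bigl\|\frac1k\sum_{j=1}^k\zeta(Y_j)\zeta(Y_j)^{\mathsf T}-S\Bigr\|\le\frac1{25}.
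\]
The last column gives the bound on $\hat c$. The upper left block, after
centering at $\hat c$, gives the bound on $\hat\Sigma$.
\end{proof}

\subsection{Rounding after one doubling}

Call a body $K$ \emph{balanced} if $\B\subset K$ and $\Sigma_K\preceq288I$. We
estimate the matrices $I+t^2\Sigma_K$ for dyadic values of $t$. A similar chain
of regularized matrices is used for spectral sparsification in \cite{KLMMS}.

\begin{proposition}[Restoring balance]\label{prop:balance}
Suppose that $\B\subset K\subset K^+$ for a convex body $K^+$ with
$\Sigma_{K^+}\preceq4\cdot288I$. With $\Ot(n^2)$ calls one can find an affine
map that, with probability at least $1-\delta$, takes $K$ to a balanced body.
\end{proposition}

\begin{proof}
\emph{Inner ellipsoids.}
By (F5), $K\subset Cn\B$. For $0<t\le1/2$, put $H_t=I+t^2\Sigma_K$. Convexity and
(F5) give
\[
 K\supset(1-t)\B+t(c_K+\Sigma_K^{1/2}\B)\supset tc_K+\tfrac12H_t^{1/2}\B,
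\]
where the second inclusion follows by comparing support functions. Call a pair
$(y_0,J)$ a \emph{$t$-frame} if
\[
 |H_t^{-1/2}(y_0-tc_K)|\le\tfrac14,\qquad\tfrac12H_t\preceq J\preceq2H_t .
\]
For such a pair,
$K\supset y_0+\frac14H_t^{1/2}\B\supset y_0+\frac16J^{1/2}\B$. The image $K'$ of
$K$ under $y\mapsto6J^{-1/2}(y-y_0)$ therefore satisfies
\begin{equation}\label{eq:frame}
 \B\subset K'\subset Cn\B,\qquad\Sigma_{K'}\preceq72t^{-2}I .
\end{equation}
A $\frac12$-frame thus gives a balanced body. The pair $(0,I)$ is a $t_0$-frame
for a sufficiently small dyadic $t_0$ of order $1/n$. It remains to pass from
$t$ to $2t$, for $t_0\le t\le1/4$.

\emph{Updating the frame.}
Suppose that a $t$-frame is known. By \eqref{eq:frame} and
Corollary~\ref{cor:body}(i), we have an $\eta$-sampler for the uniform law on $K$
that makes $\Ot(n/t)$ calls. Draw its starting point with fresh randomness, using
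Corollary~\ref{cor:body}(ii) with $R=Cn$. This takes $\Ot(n^2)$ calls, and the
point is independent of the frame.

Apply Lemma~\ref{lem:moments} with $H=(2t)^{-2}H_{2t}\succeq\Sigma_K$. By
Lemma~\ref{lem:decay}, after a constant rescaling, we may take
$d=\min\{n,1+Cnt\}$. The algorithm needs only $d$, not $H$. The conclusion of
Lemma~\ref{lem:moments} says that $(2t\hat c,\,I+(2t)^2\hat\Sigma)$ is a
$2t$-frame.

\emph{Cancellation of the scale.}
Since $nt\ge c$, the update uses $\Ot(nt)$ samples. Its cost is
\[
 \Ot(n^2)+\Ot(nt)\cdot\Ot(n/t)=\Ot(n^2),
\]
independently of $t$. There are $O(\log n)$ updates, and we divide the failure
probability equally among them.
\end{proof}

\subsection{Total cost}

\begin{theorem}[Rounding and volume]\label{thm:volume}
Let $K$ satisfy Assumption~\ref{ass:input}, and let $\delta,\eps\in(0,1/2]$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
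\item With $\Ot(n^2)$ separation queries, or $\Ot(n^3)$ membership queries, one
can find an affine map whose image $K'$ of $K$ satisfies
\[
 \B\subset K',\qquad|c_{K'}|\le1,\qquad2I\preceq\Sigma_{K'}\preceq8I
\]
with probability at least $1-\delta$.
\item With $\Ot(n^2/\eps^2)$ separation queries, or $\Ot(n^3/\eps^2)$ membership
queries, one can compute $|K|$ to relative error $\eps$ with probability at
least $1-\delta$.
\end{enumerate}
The bounds hold in the worst case, and the hidden factors are fixed powers of
$\log(nD/(\eps\delta))$.
\end{theorem}

\begin{proof}
Let $K_j=K\cap2^j\B$ for $0\le j\le\lceil\log_2D\rceil$. A query to an affine
image of $K_j$ needs at most one query to $K$. The body $K_0=\B$ is balanced,
and convexity gives $K_j\subset K_{j+1}\subset2K_j$.

Work in affine coordinates in which $K_j$ is balanced. Then $K_{j+1}$ contains
$\B$ and lies in a translate of $2K_j$, whose covariance is at most $4\cdot288I$.
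Proposition~\ref{prop:balance} balances $K_{j+1}$. After $O(\log D)$ stages, $K$
itself is balanced, and so it lies in $Cn\B$.

Apply Lemma~\ref{lem:moments} once more, with $H=\Sigma_K$ and $d=n$. By
Corollary~\ref{cor:body}, the starting point and the samples take $\Ot(n^2)$
calls. By (F5),
\[
 K\supset\hat c+\tfrac34\Sigma_K^{1/2}\B\supset\hat c+\tfrac12\hat\Sigma^{1/2}\B .
\]
The map $y\mapsto2\hat\Sigma^{-1/2}(y-\hat c)$ has the properties in (i).

The resulting body has second moment at most $9n$ and lies in $Cn\B$.
Corollary~\ref{cor:body}(ii) estimates its volume with $\Ot(n^2/\eps^2)$ calls.
Take the median of $O(\log(1/\delta))$ independent estimates, and divide by the
absolute determinant of the accumulated linear map.

We divide the failure probability among the polylogarithmically many stages.
Every subroutine has a query budget fixed by its parameters, so the counts hold
even when an earlier estimate has failed. Lemma~\ref{lem:oracle} converts calls
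into queries.
\end{proof}

\begin{remark}[Scope]
The theorem counts queries in the real-arithmetic model of
Assumption~\ref{ass:input}. We have not analyzed bit complexity or optimized the
logarithmic factors. We do not claim that the exponents are optimal. For
membership queries, Rademacher and Vempala \cite{RV} proved a lower bound of
order $n^2/\log n$, so a gap of about a factor $n$ remains in that model.
\end{remark}

\end{document}
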